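\documentclass[letterpaper,11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eor}{\hskip 3pt $\Diamond$}

\begin{document}

\title{The Optimal Constant in Spencer's Theorem and a Refinement of the Sphere--Covering Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the asymptotically optimal constant in Spencer's discrepancy theorem for systems with many constraints. If $m/n\to\infty$ and $\log m=o(n)$, then the largest discrepancy of an $m\times n$ matrix with entries in $[-1,1]$ is $(1+o(1))\sqrt{2n\log(m/n)}$, and that of $m$ sets on $n$ points is asymptotically half of this. The previous upper bound had $3$ in place of $2$. The same argument improves the union bound for large deviations of sums of independent variables. In particular, every $q$-ary code with covering radius $(1-1/q)n-t$, where $t\ge\sqrt n$, exceeds the sphere-covering bound by a factor of $\Omega(n^2/t^2)$.
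\end{abstract}

\section{Introduction}

How evenly can a two-coloring of $n$ points split each of $m$ given sets? This is the basic question of combinatorial discrepancy. Its matrix form asks for $\bx\in\{-1,1\}^n$ that makes $\|A\bx\|_\infty$ small, for a given $A\in[-1,1]^{m\times n}$. When the rows of $A$ are sign vectors, it is essentially the question of how large the covering radius of a code with $m$ words has to be. The known general answers are of two kinds.
\begin{enumerate}
\item[(i)] \textit{Union bounds:} A random $\bx$ works with positive probability if the expected number of violated constraints is less than one. This gives discrepancy $\sqrt{2n\log(2m)}$ and, for codes, the sphere-covering bound. The tail probabilities enter without loss, but no violation can be repaired.
\item[(ii)] \textit{Partial coloring bounds:} Spencer \cite{spencer} and Gluskin \cite{gluskin} showed that discrepancy $O(\sqrt{n\log(2m/n)})$ is attainable for $m\ge n$. This is the correct order when $\log m=O(n)$. The proofs lose a constant factor in the discrepancy, and hence a constant factor in the exponent of the number of rows that can be handled.
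\end{enumerate}

Our aim is a bound that has the advantages of both. The second approach has been made algorithmic \cite{bansal,lm,lrr}, and its constant has been lowered over time \cite{pv,rs}. Spencer's own bound was $11\sqrt{n\log(2m/n)}$. The best one that we know of is the following recent result \cite[Theorem~1.2]{rs}.

\begin{theorem}(Reis--Song)
For every $A\in[-1,1]^{m\times n}$ there is $\bx\in\{-1,1\}^n$ with
\[
\|A\bx\|_\infty\le\sqrt{3n\operatorname{arsinh}(10m/n)}+4 .
\]
\label{thm:rs}
\end{theorem}

As $m/n\to\infty$, this bound is $(1+o(1))\sqrt{3n\log(m/n)}$. Random sign matrices give the lower bound $(1-o(1))\sqrt{2n\log(m/n)}$, provided that $\log m=o(n)$. The union bound closes the gap only when $m$ is superpolynomial in $n$. To our knowledge, the correct constant has remained undetermined for all smaller $m$.

For codes, the corresponding gap is in the exponent. Consider binary codes with covering radius $n/2-t$, where $t\sim\sqrt{\beta n\log n}$. The sphere-covering bound requires $n^{2\beta-o(1)}$ words, Theorem~\ref{thm:rs} requires $n^{1+4\beta/3-o(1)}$, and a random code needs $n^{1+2\beta+o(1)}$. Once $t/\sqrt{n\log n}\to\infty$, Theorem~\ref{thm:rs} is weaker than the sphere-covering bound, and we know of no earlier improvement of the latter by an unbounded factor for general codes in this range (see \cite{chll} for background). In Euclidean space, by contrast, Coxeter, Few and Rogers \cite{cfr} proved that the density of any covering by equal balls is at least linear in the dimension.

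We show that the lower bound from random matrices is the truth. We also control the second-order term: if $m/n\to\infty$ and $\log(m/n)\le\sqrt n$, then the largest discrepancy is $\sqrt{2n\log(m/n)}+o(\sqrt n)$. The same method shows that, for sums of $n$ independent bounded variables and a threshold $\tau$, the union bound can be improved by a factor of order $n^2/\tau^2$. For the codes above, the answer is therefore $n^{1+2\beta+o(1)}$.

The factor $n^2/\tau^2$ has appeared before for random inputs. Li, Schramm and Zhou \cite{lsz} consider Gaussian matrices, with $\tau=\kappa\sqrt n$ for a large constant $\kappa$. They give an efficient algorithm that succeeds when the expected number of violated constraints is at most of order $n/\kappa^2$. They also show that stable algorithms fail once this number is of order $n\log^2\kappa/\kappa^2$, although solutions exist until it is of order $n$. Our result reaches $n/\kappa^2$ for every sign matrix, and allows $\kappa$ to grow with $n$.

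Section~\ref{sec:results} states the results and their limitations, and Section~\ref{sec:proof} proves them. Four technical estimates are verified in the appendices.

\section{Notation, Definitions and Main Results}
\label{sec:results}

\subsection{Notation}
We use natural logarithms and write $y_+:=\max\{y,0\}$. The point mass at $x$ is $\delta_x$, and the standard Gaussian density is $\phi$. A sum of $n$ independent uniform signs is denoted by $S_n$. We use Hoeffding's lemma \cite{hoeffding} in the following form: if $Y$ is a sum of $N$ independent variables with values in $[-1,1]$, then
\begin{equation}
\E\,e^{\theta(Y-\E Y)}\le e^{N\theta^2/2}\qquad\text{for all real }\theta .
\label{eq:hoeffding}
\end{equation}

\subsection{Definitions}
Let
\[
D(m,n):=\max_{A\in[-1,1]^{m\times n}}\ \min_{\bx\in\{-1,1\}^n}\|A\bx\|_\infty .
\]
Define $D_0(m,n)$ in the same way with $A\in\{0,1\}^{m\times n}$. Thus $D_0(m,n)$ is the largest discrepancy of $m$ sets on $n$ points.

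Let $K_q(n,r)$ be the least size of a $q$-ary code of length $n$ with covering radius at most $r$, and let $V_q(n,r)$ be the size of a Hamming ball of radius $r$. The least \emph{covering density} is
\[
\vartheta_q(n,r):=K_q(n,r)V_q(n,r)/q^n .
\]
The sphere-covering bound states that $\vartheta_q(n,r)\ge1$.

\begin{definition}
Let $\sigma\in(0,1]$. A \emph{$\sigma$-system} of length $n$ consists of a finite alphabet $\cX$, probability measures $\mu_1,\dots,\mu_n$ on $\cX$, and functions $f_{j,i}:\cX\to[-1,1]$, $1\le j\le m$, $1\le i\le n$, such that
\[
\E_{\mu_i}[f_{j,i}]=0,\qquad \E_{\mu_i}[f_{j,i}^2]\ge\sigma^2 .
\]
Its \emph{rows} are the functions $F_j(\bx):=\sum_{i=1}^n f_{j,i}(x_i)$ on $\cX^n$. Unless stated otherwise, $\bX$ has law $\mu_1\times\dots\times\mu_n$.
\end{definition}

\subsection{Main Results}

\begin{theorem}
There is an absolute constant $C$ with the following property. Let $m\ge8n$ and $L:=\log(m/n)$. Then both $\Delta=D(m,n)$ and $\Delta=2D_0(m,n)$ satisfy
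\begin{equation}
2L-C\Big(\log L+\frac{L^2}{n}\Big)\ \le\ \frac{\Delta^2}{n}\ \le\ 2L+C\log L .
\label{eq:main}
\end{equation}
\label{thm:spencer}
\end{theorem}

In particular, if $L\to\infty$ and $L=o(n)$, then $D(m,n)\sim\sqrt{2nL}$ and $D_0(m,n)\sim\sqrt{nL/2}$. If $L\le\sqrt n$, then $\Delta=\sqrt{2nL}+O(\sqrt{n/L}\,\log L)$.

\begin{theorem}
For every $\sigma\in(0,1]$ there is $c>0$, depending only on $\sigma$, with the following property. If $\tau\ge\sqrt n$ and a $\sigma$-system of length $n$ satisfies
\begin{equation}
\sum_{j=1}^m\Pr\{F_j(\bX)\ge\tau\}\le c\,\frac{n^2}{\tau^2},
\label{eq:union}
\end{equation}
then there is $\bx\in\cX^n$ with $F_j(\bx)<\tau$ for all $j$.
\label{thm:union}
\end{theorem}

\begin{corollary}
For every $q\ge2$ there is $c_q>0$ such that, if $r\ge0$ is an integer and $t:=(1-1/q)n-r\ge\sqrt n$, then
\[
c_q\,\frac{n^2}{t^2}\ \le\ \vartheta_q(n,r)\ \le\ n\log q+1 .
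\]
In particular, $\vartheta_q(n,r)=n^{1-o(1)}$ whenever $\sqrt n\le t\le n^{1/2+o(1)}$.
\label{cor:cover}
\end{corollary}

\begin{remark}
The lower bound in \eqref{eq:main} and the upper bound in Corollary~\ref{cor:cover} come from standard random constructions. The new statements are the opposite inequalities and Theorem~\ref{thm:union}.

We do not determine the exact order of $\vartheta_q(n,r)$. The two bounds differ by a factor of order $t^2/n$, and the gain over the sphere-covering bound is unbounded only when $t=o(n)$. We also do not improve the known constant for $m=n$, and we make no claim about running times. \eor
\end{remark}

\section{Proofs of the Main Results}
\label{sec:proof}

\subsection{Overview}

The case of sign matrices explains the factor $n^2/\tau^2$. For $\sqrt n\le\tau\le n/2$, the tail $\Pr\{S_n\ge\tau\}$ changes by only a constant factor when $\tau$ moves by $n/\tau$. On the other hand, Spencer's theorem shows that $\nu$ signs can handle about $\nu$ constraints with error $O(\sqrt\nu)$. If $\nu$ is of order $n^2/\tau^2$, one may therefore hope to repair $\nu$ violations with the last $\nu$ coordinates, and to pay for the error with a constant factor in \eqref{eq:union}. The difficulty is to reach a point with only $\nu$ undecided coordinates, and no violated constraint, while adding only $O(\nu)$ to the variance of each row.

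We work with product measures on $\cX^n$. Our potential is the exact expectation of a convex penalty, smoothed by independent noise of variance $\Theta(\nu)$. This expectation is multilinear, so its Hessian has trace zero. We show that on any window of about $\nu$ coordinates the negative eigenvalues of the Hessian are small. Consequently, the cost of keeping $d$ constraints frozen is proportional to $d$, and we pay it by reducing the noise. While many coordinates are untouched, a frozen constraint has a large penalty, so there are few of them. This makes the total cost $O(\nu)$.

Several ingredients are known. Freezing tight constraints is the mechanism of Lovett and Meka \cite{lm}. Second-order control of a potential, with progress measured by a Euclidean norm, is used in \cite{lrr,blv,pv}, and Reis and Song \cite{rs} argue, as we do, by perturbing an extremal point. Our first step is the method of conditional expectations \cite{as}. Truncated powers were used by Pinelis \cite{pinelis} and Bentkus \cite{bentkus} as penalties that retain the pre-factor of a tail probability. The additions here are the multilinear potential with shrinking noise and its curvature estimate, which allow the exact tails to be kept until the last $\nu$ coordinates.

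\subsection{Selecting the potential}

Let $\xi$ have the logistic density $k(z):=1/(4\cosh^2(z/2))$. For $\gamma>0$ and real $y$, define
\[
\psi_\gamma(y):=\E\big[(y+\sqrt\gamma\,\xi)_+^4\big].
\]
Primes on $\psi_\gamma$ denote derivatives in $y$.

\begin{lemma}(Smoothing)
The function $\psi_\gamma(y)$ is smooth in $(y,\gamma)$, is increasing in $y$, and satisfies:
\begin{enumerate}
\item[(i)] $\psi_\gamma''>0$, $\ |\psi_\gamma'''|\le\gamma^{-1/2}\psi_\gamma''$ and $|\psi_\gamma''''|\le\gamma^{-1}\psi_\gamma''$.
\item[(ii)] $\partial\psi_\gamma/\partial\gamma\ge\psi_\gamma''$. In particular, $\psi_\gamma$ increases with $\gamma$.
\item[(iii)] $y_+^4\le\psi_\gamma(y)\le24\,\theta^{-4}e^{\theta y}$ for all $y$ and all $0<\theta\le\gamma^{-1/2}$.
\item[(iv)] $\psi_\gamma(y)\ge6\gamma^2e^{y/\sqrt\gamma}$ for $y\le0$.
\end{enumerate}
\label{lem:smooth}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:smooth}.
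\end{IEEEproof}

Fix a $\sigma$-system for the remainder of this subsection and the next.

\begin{definition}
A \emph{state} is a sequence $\bp=(p_1,\dots,p_n)$ of probability measures on $\cX$, and $\E_\bp$ denotes expectation under their product. Coordinate $i$ is \emph{free} if $p_i$ is not a point mass. A free coordinate is \emph{fresh} if $p_i=\mu_i$, and \emph{mixed} otherwise. Given thresholds $\bb=(b_1,\dots,b_m)$, the \emph{potential} of $\bp$ is
\[
\Psi_\gamma(\bp,\bb):=\sum_{j=1}^m\E_\bp\,\psi_\gamma(F_j-b_j).
\]
\end{definition}

No $\mu_i$ is a point mass, since $\sigma>0$. The next lemma will limit the number of rows that have reached their thresholds.

\begin{lemma}(Penalty of a tight row)
Let $\gamma\ge\nu\ge1$, and let $\bp$ have $\ell$ fresh coordinates. If $\E_\bp F_j\ge b_j$, then
\[
\E_\bp\,\psi_\gamma(F_j-b_j)\ge\frac{\sigma^4(3\nu+\ell)^2}{361}.
\]
\label{lem:tight}
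\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:tight}.
\end{IEEEproof}

We perturb states as follows. Let $I$ be a set of free coordinates of $\bp$. For each $i\in I$, choose distinct letters $x_i',x_i''$ in the support of $p_i$, and put $e_i:=\delta_{x_i'}-\delta_{x_i''}$. For $\bw\in\mathbb R^I$ near zero, let $\bp(\bw)$ be the state obtained by replacing $p_i$ with $p_i+w_ie_i$ for all $i\in I$.

\begin{lemma}(Curvature)
Let $\gamma\ge\nu\ge64$ and $|I|=\lceil\nu\rceil$. Let $H$ be the Hessian of $\bw\mapsto\Psi_\gamma(\bp(\bw),\bb)$ at zero, and let $G:=\sum_j\E_\bp\,\psi_\gamma''(F_j-b_j)$. Then $H$ has zero diagonal, and
\[
\bv^TH\bv\ge-100\,G\qquad\text{for every unit vector }\bv\in\mathbb R^I .
\]
\label{lem:curv}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:curv}.
\end{IEEEproof}

\subsection{Rounding}

Set
\[
\nu_*:=2^{16},\qquad \epsilon:=\sigma^4/40000 .
\]

\begin{proposition}(Partial rounding)
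Let $\nu\ge\nu_*$. Suppose that the state $\bp^0$ has at most $\nu^{3/2}$ free coordinates and at most $2\nu$ mixed coordinates, and that
\[
\E_{\bp^0}F_j\le b_j\ \text{ for all } j,\qquad \Psi_{2\nu}(\bp^0,\bb)\le\epsilon\nu^3 .
\]
Then there is a state $\bp$ with fewer than $\nu$ free coordinates such that
\[
\E_{\bp}F_j\le b_j\ \text{ for all } j,\qquad \Psi_{\nu}(\bp,\bb)\le\epsilon\nu^3 .
\]
\label{prop:partial}
\end{proposition}

\begin{IEEEproof}
Let $u(\bp):=\sum_i(1-\|p_i\|_2^2)$. This is non-negative and at most the number of free coordinates. For $0\le u\le\nu^{3/2}$, define
\begin{equation}
\gamma(u):=\nu+\frac{\nu u}{2(u+\nu)}+\frac{u}{2\sqrt\nu}.
\label{eq:schedule}
\end{equation}
Then $\nu\le\gamma(u)\le2\nu$. Let $\mathcal K$ be the set of states $\bp$ such that
\begin{enumerate}
\item[(a)] at most $\nu^{3/2}$ coordinates are free and at most $2\nu$ are mixed;
\item[(b)] $\E_\bp F_j\le b_j$ for all $j$;
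\item[(c)] $\Psi_{\gamma(u(\bp))}(\bp,\bb)\le\epsilon\nu^3$.
\end{enumerate}
Being a point mass and being equal to $\mu_i$ are closed conditions on $p_i$, so (a) defines a finite union of closed sets. Hence $\mathcal K$ is compact. It contains $\bp^0$ by Lemma~\ref{lem:smooth}(ii). Let $\bp$ minimize $u(\cdot)$ over $\mathcal K$, and write $u:=u(\bp)$ and $\gamma:=\gamma(u)$. Since $\gamma\ge\nu$, it suffices to show that $\bp$ has fewer than $\nu$ free coordinates.

Suppose that it has at least $\nu$. Choose a set $I$ of $\lceil\nu\rceil$ free coordinates that contains as many mixed ones as possible. Either $I$ consists of mixed coordinates, or it contains all of them. Since $\lceil\nu\rceil\le2\nu$, in both cases $\bp(\bw)$ satisfies (a) for all small $\bw$.

Let $J:=\{j:\E_\bp F_j=b_j\}$. The number of fresh coordinates is at least $u-2\nu$. Lemma~\ref{lem:tight} and (c) therefore give
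\begin{equation}
|J|\le\frac{361\,\epsilon\nu^3}{\sigma^4(u+\nu)^2}\le\frac{\nu^3}{100(u+\nu)^2}.
\label{eq:J}
\end{equation}
Let $U\subset\mathbb R^I$ be the subspace of vectors $\bw$ that satisfy
\[
\sum_{i\in I}w_i\big(f_{j,i}(x_i')-f_{j,i}(x_i'')\big)=0\quad(j\in J),\qquad
\sum_{i\in I}w_i\big(p_i(x_i')-p_i(x_i'')\big)=0,
\]
and are orthogonal to the gradient of $\bw\mapsto\Psi_\gamma(\bp(\bw),\bb)$ at zero. Its codimension $d$ satisfies $d\le|J|+2\le\nu/2$, so $\dim U\ge\nu/2$.

Let $H$ and $G>0$ be as in Lemma~\ref{lem:curv}, and take orthonormal bases of $U$ and $U^\perp$. The values $\bv^TH\bv$ at all these basis vectors add up to $\operatorname{tr}H=0$. Each of the $d$ values from $U^\perp$ is at least $-100G$. Hence some unit vector $\bw\in U$ satisfies
\begin{equation}
\bw^TH\bw\le\frac{200\,Gd}{\nu}\le G\Big(\frac{2\nu^2}{(u+\nu)^2}+\frac{400}{\nu}\Big),
\label{eq:direction}
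\end{equation}
where the second inequality uses \eqref{eq:J}.

Consider the states $\bp(s\bw)$ for small real $s$. They satisfy (b), because the means of the rows in $J$ do not change and the other inequalities are strict at $s=0$. Since $\|e_i\|_2^2=2$, the definition of $U$ gives $u(\bp(s\bw))=u-2s^2$. Put
\[
h(s):=\Psi_{\gamma(u-2s^2)}(\bp(s\bw),\bb).
\]
Then $h'(0)=0$. Lemma~\ref{lem:smooth}(ii) gives $\partial\Psi_\gamma/\partial\gamma\ge G$ at $\bp$, so
\begin{align*}
h''(0)&=\bw^TH\bw-4\gamma'(u)\,\frac{\partial\Psi_\gamma}{\partial\gamma}(\bp,\bb)\\
&\le G\Big(\frac{2\nu^2}{(u+\nu)^2}+\frac{400}{\nu}\Big)-G\Big(\frac{2\nu^2}{(u+\nu)^2}+\frac{2}{\sqrt\nu}\Big)<0 .
\end{align*}
Here we used \eqref{eq:schedule}, \eqref{eq:direction} and $\sqrt\nu\ge256$. Thus (c) also holds for small $s\ne0$. We have found a point of $\mathcal K$ with a smaller value of $u(\cdot)$, which is a contradiction.
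\end{IEEEproof}

\begin{proposition}(Full rounding)
Let $\nu\ge\nu_*$ and $b_1,\dots,b_m\ge0$. If
\begin{equation}
\sum_{j=1}^m\E\,\psi_{2\nu}(F_j(\bX)-b_j)\le\epsilon\nu^3,
\label{eq:budget}
\end{equation}
then there is $\bx\in\cX^n$ with $F_j(\bx)<b_j+1100\sqrt\nu$ for all $j$.
\label{prop:full}
\end{proposition}

\begin{IEEEproof}
We first find a state $\bp^0$ to which Proposition~\ref{prop:partial} applies. If $n\le\nu^{3/2}$, take $\bp^0=(\mu_1,\dots,\mu_n)$. Otherwise let $\ell:=\lfloor\nu^{3/2}\rfloor$. By averaging, the first $n-\ell$ coordinates can be replaced with point masses so that the resulting state $\bp^0$ has $\Psi_{2\nu}(\bp^0,\bb)\le\epsilon\nu^3$. If $\E_{\bp^0}F_j\ge b_j$ for some $j$, then by Lemma~\ref{lem:tight} this row alone contributes more than $\sigma^4\nu^3/361>\epsilon\nu^3$, which is impossible. In both cases $\bp^0$ has no mixed coordinates and meets all the hypotheses.

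Next, we show that the proposition can be iterated. Let $\bp$ be the state that it provides, and let $y_j:=\E_\bp F_j-b_j\le0$. Since fewer than $\nu$ coordinates are free,
\begin{align}
\E_\bp\,\psi_\nu(F_j-b_j-4\sqrt\nu)&\le24\nu^2e^{y_j/\sqrt\nu-4+1/2}\label{eq:it1}\\
&\le4e^{-7/2}\,\psi_\nu(y_j)\label{eq:it2}\\
&\le\tfrac18\,\E_\bp\,\psi_\nu(F_j-b_j).\label{eq:it3}
\end{align}
Here \eqref{eq:it1} uses Lemma~\ref{lem:smooth}(iii) and \eqref{eq:hoeffding} with $\theta=\nu^{-1/2}$, \eqref{eq:it2} uses Lemma~\ref{lem:smooth}(iv), and \eqref{eq:it3} uses Jensen's inequality and $e^{7/2}>32$. Let $\nu':=\nu/2$ and $b_j':=b_j+4\sqrt\nu$. Summing over $j$ gives $\Psi_{2\nu'}(\bp,\bb')\le\epsilon\nu'^3$. Moreover, $\bp$ has fewer than $2\nu'\le\nu'^{3/2}$ free coordinates. So $(\bp,\bb',\nu')$ meets the hypotheses of Proposition~\ref{prop:partial}, provided that $\nu'\ge\nu_*$.

Repeat this step while the halved parameter is at least $\nu_*$. We end with a state $\bp$ that has fewer than $2\nu_*$ free coordinates and satisfies
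\[
\E_\bp F_j\le b_j+4\sqrt\nu\sum_{k\ge0}2^{-k/2}\le b_j+14\sqrt\nu\qquad\text{for all }j.
\]
Choose each $x_i$ in the support of $p_i$. Then $F_j(\bx)\le\E_\bp F_j+4\nu_*$, and $4\nu_*\le1024\sqrt\nu$.
\end{IEEEproof}

\subsection{Exact asymptotics of the penalty}

To verify \eqref{eq:budget} under \eqref{eq:union}, we must compare the expected penalty of a row with its tail probability, up to a constant factor. Both have the pre-factor $\sqrt n/\tau$ of Bahadur and Ranga Rao \cite{br}. Our proof follows the tilting and Berry--Esseen argument of \cite[Theorem~3.7.4]{dz}, in the non-asymptotic form for non-identical summands used by Altu\u{g} and Wagner \cite{aw}.

For a row $F$ of a $\sigma$-system, let $\Lambda(\theta):=\log\E\,e^{\theta F(\bX)}$ and $\Lambda^*(\tau):=\sup_\theta\{\theta\tau-\Lambda(\theta)\}$. Put $a:=e^2/\sigma^2$.

\begin{proposition}(Exact asymptotics)
There are $\eta,c_1,C_1>0$, depending only on $\sigma$, such that the following hold whenever $\sqrt n\le\tau\le\eta n$.
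\begin{enumerate}
\item[(i)] $\displaystyle\Pr\{F(\bX)\ge\tau\}\ge c_1\frac{\sqrt n}{\tau}\,e^{-\Lambda^*(\tau)}$.
\item[(ii)] If $\sqrt\gamma\le n/(2a\tau)$ and $b=\tau-n/(a\tau)$, then
\[
\E\,\psi_\gamma(F(\bX)-b)\le C_1\Big(\frac n\tau\Big)^4\,\frac{\sqrt n}{\tau}\,e^{-\Lambda^*(\tau)}.
\]
\end{enumerate}
\label{prop:exact}
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:exact}.
\end{IEEEproof}

\subsection{The union bound and covering codes}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:union}]
Let $\eta':=\min\{\eta,\,1/(1100a\sqrt{\nu_*})\}$ and
\[
c:=\min\Big\{\eta'^2,\ \frac{\epsilon c_1}{C_1(1100a)^6}\Big\}.
\]
If $\tau>\eta'n$, then the right side of \eqref{eq:union} is less than one, and the ordinary union bound applies. Otherwise, set
\[
\sqrt\nu:=\frac{n}{1100a\tau},\qquad b:=\tau-1100\sqrt\nu=\tau-\frac{n}{a\tau}.
\]
Then $\nu\ge\nu_*$ and $\sqrt{2\nu}\le n/(2a\tau)$. Also $b\ge0$, because $\tau\ge\sqrt n$. The two parts of Proposition~\ref{prop:exact} give
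\[
\sum_j\E\,\psi_{2\nu}(F_j(\bX)-b)\le\frac{C_1}{c_1}\Big(\frac n\tau\Big)^4\sum_j\Pr\{F_j(\bX)\ge\tau\}\le\frac{cC_1}{c_1}\Big(\frac n\tau\Big)^6\le\epsilon\nu^3 .
\]
Proposition~\ref{prop:full} now provides $\bx$ with $F_j(\bx)<\tau$ for all $j$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Corollary~\ref{cor:cover}]
Let $\mathbf y_1,\dots,\mathbf y_m$ be a code with covering radius at most $r$. Take each $\mu_i$ uniform on the $q$ letters, and $f_{j,i}(x):=\mathbf 1\{x=y_{j,i}\}-1/q$. This is a $\sigma$-system with $\sigma^2=(q-1)/q^2$. The event $F_j(\bx)\ge t$ says that $\bx$ is within distance $r$ of $\mathbf y_j$, and it has probability $\pi:=V_q(n,r)/q^n$. These events cover the space, so \eqref{eq:union} fails for $\tau=t$. Hence $m\pi>c\,n^2/t^2$.

Conversely, $m=\lceil n\log q/\pi\rceil$ independent uniform words leave $q^n(1-\pi)^m<1$ words uncovered on average. Some choice therefore covers the space, and $m\pi\le n\log q+1$.
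\end{IEEEproof}

\subsection{The constant in Spencer's theorem}

We now prove Theorem~\ref{thm:spencer}. Note that $L>2$. All implied constants below are absolute.

\subsubsection{Upper bound}
We claim that for every $A\in[-1,1]^{m\times n}$ there is $\bx\in\{-1,1\}^n$ with
\begin{equation}
\Big(\|A\bx\|_\infty+\Big|\sum_ix_i\Big|\Big)^2\le n\big(2L+O(\log L)\big).
\label{eq:claim}
\end{equation}
This bounds $D(m,n)$. It also bounds $2D_0(m,n)$: given a $0/1$ matrix $N$, apply it to $A_{j,i}=2N_{j,i}-1$, and use $2\|N\bx\|_\infty\le\|A\bx\|_\infty+|\sum_ix_i|$.

Let $\epsilon$ correspond to $\sigma^2=1/2$. Fix $B\ge1$ with $384(8+B)e^{-B/2}\le\epsilon/2$, and let $B':=500(8+B)^3/\epsilon$.

Suppose first that $n<B'L^3$, so that $\log(n+1)=O(\log L)$. Let $\bX$ be uniform on $\{-1,1\}^n$, and put $b^2:=2n\log(4m(n+1))$. Then $\Pr\{|\sum_iX_i|\le1\}\ge1/(n+1)$, while \eqref{eq:hoeffding} gives
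\[
\Pr\{\|A\bX\|_\infty\ge b\}\le2me^{-b^2/(2n)}=\frac1{2(n+1)} .
\]
So some $\bx$ has $|\sum_ix_i|\le1$ and $\|A\bx\|_\infty\le\min\{b,n\}$. The left side of \eqref{eq:claim} is then at most $b^2+2n+1$, as required.

Now suppose that $n\ge B'L^3$. Define
\[
b^2:=n(2L+2\log L+B),\qquad \nu:=\frac{n^2}{2b^2}.
\]
Then $n/((8+B)L)\le\nu\le n$. By the choice of $B'$, we have $\nu\ge\nu_*$ and $500n^2\le\epsilon\nu^3$.

Use the uniform measure on the alphabet $\{-1,1\}^2$, whose letters we write as $(x,z)$. For each $j$, take the four rows
\begin{equation}
\pm\sum_iA_{j,i}x_i\ \pm\ \sum_i(1-|A_{j,i}|)z_i ,
\label{eq:rows}
\end{equation}
each with threshold $b$. Add the two rows $\pm\sum_ix_i$, each with threshold $0$. Every summand has mean zero, lies in $[-1,1]$, and has variance at least $1/2$. So this is a $\sigma$-system with $\sigma^2=1/2$.

Apply Lemma~\ref{lem:smooth}(iii) and \eqref{eq:hoeffding} with $\theta=b/n=(2\nu)^{-1/2}$. The $4m$ rows \eqref{eq:rows} contribute at most
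\[
4m\cdot96\nu^2e^{-b^2/(2n)}=384\,\nu^2e^{-B/2}\,\frac nL\le\frac{\epsilon\nu^3}{2}
\]
to the left side of \eqref{eq:budget}. The same estimate with $\theta=(2n)^{-1/2}$ shows that the last two rows contribute at most $192e^{1/4}n^2\le250n^2\le\epsilon\nu^3/2$.

Thus Proposition~\ref{prop:full} applies. Averaging the inequalities for the two rows in \eqref{eq:rows} that differ only in the second sign eliminates the $z_i$. We obtain
\[
\|A\bx\|_\infty<b+1100\sqrt\nu,\qquad\Big|\sum_ix_i\Big|<1100\sqrt\nu .
\]
Since $b\sqrt\nu=n/\sqrt2$ and $\nu\le n$, we have $(b+2200\sqrt\nu)^2=b^2+O(n)$. This proves \eqref{eq:claim}.

\subsubsection{Lower bound}
For $\tau>0$, let $\pi:=\Pr\{S_n\ge\tau\}$. Let $A$ have independent uniform sign entries, and let $N_{j,i}:=(A_{j,i}+1)/2$. For fixed $\bx$, the variable $(A\bx)_j$ has the law of $S_n$, and $2(N\bx)_j$ has the law of $S_n+\sum_ix_i$. By the symmetry of $S_n$, each has absolute value at least $\tau$ with probability at least $\pi$. The rows are independent, and $2^n(1-\pi)^m<1$ if $m\pi\ge n$. Therefore
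\begin{equation}
\pi\ge e^{-L}\quad\Longrightarrow\quad D(m,n)\ge\tau\ \text{ and }\ 2D_0(m,n)\ge\tau .
\label{eq:random}
\end{equation}

Let $T:=2L-B''(\log L+L^2/n)$, where $B''$ is a large absolute constant. If $T<1$, then the left side of \eqref{eq:main} is negative for $C\ge B''+2$, and there is nothing to prove. Otherwise put $\tau:=\sqrt{nT}\ge\sqrt n$. Since $T>0$, we have $L<2n/B''$, and hence $\tau^2\le2nL\le4n^2/B''$. For large $B''$ we may thus apply Proposition~\ref{prop:exact}(i) to $S_n$, with $\sigma=1$. In this case
\[
\Lambda^*(\tau)=n\sum_{k\ge1}\frac{(\tau/n)^{2k}}{2k(2k-1)}\le\frac T2+\frac{T^2}{n}.
\]
As $T\le2L$, it follows that
\[
\pi\ge\frac{c_1}{\sqrt{2L}}\,L^{B''/2}\exp\Big\{-L+\Big(\frac{B''}2-4\Big)\frac{L^2}{n}\Big\}\ge e^{-L}
\]
for large $B''$. By \eqref{eq:random}, $\Delta^2/n\ge T$. This completes the proof of Theorem~\ref{thm:spencer}.

\appendices

\section{Proof of Lemma~\ref{lem:smooth}}
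\label{app:smooth}

Write $s:=\sqrt\gamma$. We have
\begin{equation}
\psi_\gamma(y)=\int_0^\infty \frac{z^4}{s}\,k\Big(\frac{z-y}{s}\Big)dz,\qquad
\psi_\gamma''(y)=\int_0^\infty \frac{12z^2}{s}\,k\Big(\frac{z-y}{s}\Big)dz .
\label{eq:kernel}
\end{equation}
All derivatives of $k$ decay exponentially, which gives smoothness. Monotonicity in $y$ is clear from the definition. Direct calculation gives
\[
k'(z)=-k(z)\tanh(z/2),\qquad k''(z)=\tfrac12k(z)\big(3\tanh^2(z/2)-1\big).
\]
Hence $|k'|\le k$ and $|k''|\le k$. Differentiating the second integral in \eqref{eq:kernel} proves (i).

For (ii), let $g(z):=4z_+^3$. Differentiation in $s$ and an integration by parts give, respectively,
\[
\frac{\partial\psi_\gamma(y)}{\partial s}=\E[\xi\,g(y+s\xi)],\qquad
s\,\psi_\gamma''(y)=\E[\tanh(\xi/2)\,g(y+s\xi)].
\]
The function $\omega(z):=z-2\tanh(z/2)$ is odd and has the sign of $z$, and $g$ is non-decreasing. Therefore
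\[
\frac{\partial\psi_\gamma(y)}{\partial s}-2s\,\psi_\gamma''(y)=\E\big[\omega(\xi)\big(g(y+s\xi)-g(y)\big)\big]\ge0 .
\]
Dividing by $2s$ gives (ii).

The first inequality in (iii) is Jensen's. Substituting $k(z)\le e^{-z}$ in \eqref{eq:kernel} gives $\psi_\gamma(y)\le24s^4e^{y/s}$. The second inequality in (iii) follows, since $\psi_\gamma\le\psi_{\theta^{-2}}$ by (ii). Finally, $k(z)\ge e^{-z}/4$ for $z\ge0$, which gives (iv).

\section{Proof of Lemma~\ref{lem:tight}}
\label{app:tight}

Let $Y$ be the sum of the $f_{j,i}(X_i)$ over the fresh coordinates. It has mean zero and variance $v\ge\sigma^2\ell$. Apply Jensen's inequality in the remaining coordinates, and use $\E_\bp F_j\ge b_j$ and the monotonicity of $\psi_\gamma$. With Lemma~\ref{lem:smooth}(iii) and (iv), this gives
\[
\E_\bp\,\psi_\gamma(F_j-b_j)\ge\E\,\psi_\gamma(Y)\ge\max\{\psi_\gamma(0),\,\E Y_+^4\}\ge\max\{\nu^2,\,\E Y_+^4\}.
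\]
Suppose that $v\ge1$. The summands lie in $[-1,1]$, so $\E Y^4\le3v^2+v\le4v^2$. H\"older's inequality then gives $\E|Y|\ge v^{3/2}/(\E Y^4)^{1/2}\ge\sqrt v/2$. Hence
\[
\E Y_+^4\ge(\E Y_+)^4=(\E|Y|/2)^4\ge(v/16)^2 .
\]
If $v<1$, then $v/16\le\nu$. In both cases, the square root of the expected penalty is at least
\[
\max\Big\{\nu,\frac v{16}\Big\}\ge\frac{3\nu+v}{19}\ge\frac{\sigma^2(3\nu+\ell)}{19}.
\]

\section{Proof of Lemma~\ref{lem:curv}}
\label{app:curv}

Both $H$ and $G$ are sums over the rows, so it suffices to treat a single row. We drop the index $j$. The expectation under $\bp(\bw)$ is affine in each $w_i$, so $H_{i,i}=0$.

Let $g:=\psi_\gamma''$ and $\alpha:=\nu^{-1/2}\le1/8$. In this appendix $\bX$ has law $p_1\times\dots\times p_n$. Put $Y:=F(\bX)-b$, so that $G=\E\,g(Y)$, and put $Z_i(s):=s-f_i(X_i)$ for $s\in[-1,1]$. Note that $|Z_i(s)|\le2$. For distinct $i,l\in I$, the entry $H_{i,l}$ is the expectation of a mixed second difference of $\psi_\gamma$. Thus, with oriented integrals,
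\begin{equation}
H_{i,l}=\int_{f_i(x_i'')}^{f_i(x_i')}\int_{f_l(x_l'')}^{f_l(x_l')}\E\,g\big(Y+Z_i(s)+Z_l(t)\big)\,dt\,ds .
\label{eq:mixed}
\end{equation}

By Lemma~\ref{lem:smooth}(i), $|g'|\le\alpha g$ and $|g''|\le\alpha^2g$. The first bound implies $g(y+z)\le e^{4\alpha}g(y)\le2g(y)$ for $|z|\le4$. Taylor's theorem then gives
\begin{equation}
|g(y+z)-g(y)-zg'(y)|\le16\alpha^2g(y),\qquad|z|\le4 .
\label{eq:taylor}
\end{equation}
Define $\beta_i(s):=\E[Z_i(s)g'(Y)]/G$, so that $|\beta_i(s)|\le2\alpha$. By \eqref{eq:taylor}, the integrand in \eqref{eq:mixed} is within $16\alpha^2G$ of $G(1+\beta_i(s)+\beta_l(t))$. It is therefore within $20\alpha^2G$ of $G(1+\beta_i(s))(1+\beta_l(t))$. Let
\[
\zeta_i:=\int_{f_i(x_i'')}^{f_i(x_i')}(1+\beta_i(s))\,ds ,
\]
and note that $|\zeta_i|\le5/2$. The domain of integration in \eqref{eq:mixed} has area at most $4$. Hence
\[
H=G\big(\boldsymbol\zeta\boldsymbol\zeta^T-\operatorname{diag}(\zeta_i^2)+R\big),
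\]
where $R$ is symmetric, has zero diagonal, and has entries of absolute value at most $80/\nu$. Each row of $R$ has $\lceil\nu\rceil-1<\nu$ off-diagonal entries, so the operator norm of $R$ is at most $80$. The matrix $\boldsymbol\zeta\boldsymbol\zeta^T$ is positive semidefinite. Thus $\bv^TH\bv\ge-(25/4+80)G\ge-100G$ for every unit vector $\bv$.

\section{Proof of Proposition~\ref{prop:exact}}
\label{app:exact}

Take $\eta:=\phi(\sqrt a)/(8a)$. For $0\le\theta\le1$, the tilt of $\mu_i$ by $e^{\theta f_i}$ has density at least $e^{-2}$ with respect to $\mu_i$. The variance of $f_i$ under the tilted measure thus lies in $[1/a,1]$, and $n/a\le\Lambda''(\theta)\le n$. Since $\Lambda'(0)=0$ and $a\tau/n\le1$, there is $\lambda$ with $\Lambda'(\lambda)=\tau$ and
\begin{equation}
\frac\tau n\le\lambda\le\frac{a\tau}{n}\le\frac{\phi(\sqrt a)}{8}\le\frac1{20}.
\label{eq:lambda}
\end{equation}
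By convexity, $\Lambda^*(\tau)=\lambda\tau-\Lambda(\lambda)$.

Let $\tilde{\mathrm P}$ and $\tilde\E$ refer to the product of the measures tilted by $\lambda$, and put $Z:=F(\bX)-\tau$. Under $\tilde{\mathrm P}$, the variable $Z$ has mean zero and variance $s^2:=\Lambda''(\lambda)\in[n/a,n]$. Hence
\begin{equation}
\frac{\sqrt n}{a\tau}\le\frac1{\lambda s}\le\frac{\sqrt{an}}{\tau}\le\sqrt a .
\label{eq:ls}
\end{equation}
For every non-negative function $g$, a change of measure gives
\begin{equation}
\E\,g(Z)=e^{-\Lambda^*(\tau)}\,\tilde\E\big[e^{-\lambda Z}g(Z)\big].
\label{eq:tilt}
\end{equation}

We use the Berry--Esseen theorem for independent, not necessarily identical, centered summands $Z_i$ with total variance $s^2$. It states that the distribution function of their sum differs from that of $\mathcal N(0,s^2)$ by at most $s^{-3}\sum_i\tilde\E|Z_i|^3$; in fact the constant $0.7975$ suffices \cite{vanbeek}. Here $|Z_i|\le2$, so the error is at most $2/s$, and the error in the probability of any interval is at most $4/s$. With \eqref{eq:lambda} and \eqref{eq:ls}, this yields
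\begin{align}
\tilde{\mathrm P}\{0\le Z\le1/\lambda\}&\ge\frac{\phi(\sqrt a)}{\lambda s}-\frac4s\ge\frac{\phi(\sqrt a)}{2\lambda s},\label{eq:low}\\
\tilde{\mathrm P}\{z\le Z\le z+1/\lambda\}&\le\frac{\phi(0)}{\lambda s}+\frac4s\le\frac1{\lambda s}\qquad\text{for all real }z.\label{eq:up}
\end{align}
By \eqref{eq:tilt} and \eqref{eq:low},
\[
\Pr\{Z\ge0\}\ge e^{-\Lambda^*(\tau)}\,\frac{\phi(\sqrt a)}{2e\lambda s}.
\]
Together with \eqref{eq:ls}, this proves (i).

For (ii), the bound \eqref{eq:lambda} shows that $F(\bX)-b\le Z+1/\lambda$ and $3\lambda/2\le\gamma^{-1/2}$. Apply Lemma~\ref{lem:smooth}(iii) with $\theta=\lambda/2$ when $z\ge0$, and with $\theta=3\lambda/2$ when $z<0$. This gives
\[
e^{-\lambda z}\,\psi_\gamma(z+1/\lambda)\le640\,\lambda^{-4}e^{-\lambda|z|/2}\qquad\text{for all real }z .
\]
Splitting the line into intervals of length $1/\lambda$ and using \eqref{eq:up}, we get
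\[
\tilde\E\,e^{-\lambda|Z|/2}\le\frac2{\lambda s}\sum_{k\ge0}e^{-k/2}\le\frac6{\lambda s}.
\]
By \eqref{eq:tilt}, it follows that
\[
\E\,\psi_\gamma(F(\bX)-b)\le\frac{3840}{\lambda^4}\cdot\frac1{\lambda s}\,e^{-\Lambda^*(\tau)} .
\]
Now \eqref{eq:lambda} and \eqref{eq:ls} give (ii), with $C_1=3840\sqrt a$.

\end{document}
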